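\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb R}
\def\de{\operatorname{dist}_\e}
\def\dv{\operatorname{div}}

\title{The motion of nonlocal-interaction vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the planar vortex dynamics generated by quadratic nonlocal energies of $S^1$-valued functions with interaction range $\e$. Their $L^2$-gradient flow is the nonlocally coupled Kuramoto model. Although these energies have the same $\Gamma$-limit as the Ginzburg-Landau energies, we show that they have a different motion law. If the natural frequencies have a small spread, which may be smaller than any power of $\e$, then vortices follow the gradient flow of the renormalized energy at exactly two thirds of the Ginzburg-Landau speed. The factor does not depend on the kernel, and is due to a second core, of radius about $\e^{3/2}$, created by the motion. With no spread, two thirds is an upper bound for the initial speed, and there are well-prepared vortices which do not move at all.
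\end{abstract}

\section{Introduction}
Solci \cite{Solci} has proved that the scaled Bourgain-Brezis-Mironescu energies \cite{BBM}
\begin{equation}\label{F}
F_\e(u)=\frac1{\e^{d+2}|\log\e|}\int_{\Omega\times\Omega}\rho\Bigl(\frac{x-y}\e\Bigr)|u(x)-u(y)|^2\,dx\,dy,
\end{equation}
restricted to $S^1$-valued functions, $\Gamma$-converge to a vortex energy. At this level they behave like the Ginzburg-Landau energies \cite{BBH} and the lattice $XY$ energies \cite{AC}; see also \cite{ABSS} for a fractional model. Their distinctive feature is that the singularity need not be smoothed or removed, since $x/|x|$ has finite energy.

A central purpose of the theory of vortex energies is to predict how vortices move. For the planar Ginzburg-Landau heat flow, with time accelerated by $|\log\e|$, the positions $a=(a_1,\dots,a_N)$ of the vortices obey
\begin{equation}\label{GL}
\pi\dot a=-\nabla W(a),
\end{equation}
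where $W$ is the renormalized energy \cite{Lin,JS,SS}. On a lattice, vortices are trapped by local minima, and a law of this type has been recovered through a scheme with a dissipation defined on the vortex measures \cite{ADGP}. The thresholding scheme analyzed in \cite{LY} decreases an energy of the form \eqref{F}, but for a mollified metric. Energies \eqref{F} have no lattice barriers, so one may ask whether their own $L^2$-gradient flow gives \eqref{GL}. With $u=e^{i\theta}$ and $\rho_\e=\e^{-2}\rho(\cdot/\e)$, this flow is the case $\sigma=0$ of
\begin{equation}\label{K}
\frac{\partial_t\theta}{|\log\e|}=\sigma\omega+\frac1{\e^2}\operatorname{Im}(w\bar u),\qquad w=\rho_\e*(\hbox{local mean of }u).
\end{equation}
This is Kuramoto's model \cite{Kuramoto} with nonlocal coupling, in which $\sigma\omega$ is the natural frequency of an oscillator. Its phase singularities have been widely studied by numerical and formal methods \cite{SK,MLS,Laing}, but we know of no rigorous motion law for them.

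We prove that the answer is negative, and we identify the law that replaces \eqref{GL}. If the frequencies are spread over a small interval, for instance if $\sigma=\e^{k}$ for some $k>0$, then as $\e\to0$
\begin{equation}\label{law}
\frac{3\pi}2\,\dot a=-\nabla W(a)
\end{equation}
until vortices collide or reach the boundary. If $\sigma=0$, then \eqref{GL} fails for all well-prepared data which are not at an equilibrium of $W$.

\smallskip
The factor $3/2$ can be explained as follows. The field $w$ is smooth at scale $\e$, and vanishes linearly at the centre of a vortex. A spin at distance $r<\e$ from the centre feels a field of size $r/\e$, so it aligns with $w$ in a time of order $\e^3/(r|\log\e|)$. A vortex of unit speed passes by in a time of order $r$. Hence the spins follow the singular profile $x/|x|$ down to the distance $r_\e=(\e^3/|\log\e|)^{1/2}$, and the rate of dissipation is
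$$
\frac1{|\log\e|}\int_{r_\e<|x|<1}|\dot a\cdot\nabla\arg x|^2\,dx\approx\frac{3\pi}2|\dot a|^2 .
$$
The energy only sees the scales between $\e$ and $1$. One third of the friction comes from smaller scales, which leave no trace in the $\Gamma$-limit.

Two obstacles stand between this computation and a proof. First, the friction depends on the differential of $w$ at its zero, so the shape of the core has to be determined. We do this by showing that $x/|x|$ is a nondegenerate local minimizer. Second, a spin that points opposite to $w$ is at rest, and yet exerts a force on the vortex. A moving vortex produces such spins in its wake, and a set of them of area about $\e^3$ can balance the driving force. They are unstable, but their lifetime cannot be bounded in terms of energy and dissipation. We bound it by using the monotonicity of the phase with respect to $\omega$, in the manner of Sturm's oscillation theory and of Wegner's estimate \cite{Wegner}. With these tools, we conclude by matching lower bounds for the velocity and for the slope, following the scheme of Sandier and Serfaty \cite{SS}.

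\medskip
The paper is organized as follows. Section \ref{prel} contains the notation and the statements. Section \ref{stab} is static: we prove the stability of vortex configurations and bound the slope of the energy. In Section \ref{align} we analyze the flow at the scale $\e^{3/2}$ and show that the spins align with the field. In Section \ref{proofs} we bound the velocity and prove the theorems.

\section{Preliminaries and statement of the main result}\label{prel}
Let $\Omega\subset\R^2\simeq\mathbb C$ be a smooth, bounded, simply connected domain. We write $L=|\log\e|$ and $z\cdot z'=\operatorname{Re}(z\bar z')$. The kernel $\rho\in C^2(\R^2)$ is radial and nonincreasing in $|\xi|$, with $\{\rho>0\}=B_1$. We normalize it by $\int\rho(\xi)|\xi|^2d\xi=4$, so that \eqref{K} with $\sigma=0$ is formally the heat equation $\partial_t\theta=L\Delta\theta$.

\subsection{The energies and the flow}
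Fix a bounded probability density $g$ on $[-1,1]$. An oscillator is a point $p=(x,\omega)$ of $\Sigma=\Omega\times[-1,1]$, which is endowed with the measure $dp=g(\omega)\,dx\,d\omega$. A second oscillator is denoted by $q=(y,\omega')$, and $\|\cdot\|$ is the norm of $L^2(\Sigma)$. Functions on $\Omega$ are regarded as functions on $\Sigma$. For measurable $u\colon\Sigma\to S^1$ we set
\begin{gather*}
E_\e(u)=\frac1{4\e^2}\iint\rho_\e(x-y)|u(p)-u(q)|^2\,dp\,dq,\\
w(x)=\int\rho_\e(x-y)u(q)\,dq,\qquad G(u)=\frac1{\e^2}\operatorname{Im}(w\bar u).
\end{gather*}
If $u$ does not depend on $\omega$, then $E_\e(u)=\frac L4F_\e(u)$. Note that $\int G(u)\,dp=0$ and
$$
E_\e'(u)f:=\frac d{ds}\Big|_{s=0}E_\e(ue^{isf})=-\int G(u)f\,dp .
$$
Given $\sigma\ge0$ and $u^0_\e\in L^1(\Omega;S^1)$, we consider the solution $u=e^{i\theta}$ of
\begin{equation}\label{flow}
\partial_t\theta=L\bigl(\sigma\omega+G(u)\bigr),\qquad u(x,\omega,0)=u_\e^0(x).
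\end{equation}
This is a globally Lipschitz differential equation in $L^\infty(\Sigma)$, so it has a unique global solution. For $\sigma=0$ it is the $L^2$-gradient flow of $\frac{L^2}4F_\e$.

\subsection{Canonical maps}
Fix degrees $d_1,\dots,d_N\in\{\pm1\}$, and let $\Omega^N_*$ be the set of $N$-tuples of distinct points of $\Omega$. For $a\in\Omega_*^N$ let $r_a(x)=\min_j|x-a_j|$. The canonical map $u_a=e^{i\theta_a}$ is defined, up to a constant phase, by $\nabla\theta_a=\nabla^\perp\Phi_a$, where $\Delta\Phi_a=2\pi\sum_jd_j\delta_{a_j}$ in $\Omega$ and $\Phi_a=0$ on $\partial\Omega$. We use the following classical facts (see \cite{BBH,SS}). The multivalued function $\theta_a$ is harmonic, $\partial_\nu\theta_a=0$ on $\partial\Omega$, and $\theta_a=d_j\arg(x-a_j)+\Theta_j$ near $a_j$, with $\Theta_j$ smooth in $x$ and $a$. The renormalized energy
$$
W(a)=\lim_{r\to0}\Bigl(\frac12\int_{\{r_a>r\}}|\nabla\theta_a|^2dx-N\pi|\log r|\Bigr)
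$$
is smooth on $\Omega^N_*$. If $X\in C_c^\infty(\Omega;\R^2)$ equals a constant $X_j$ near each $a_j$, then
\begin{equation}\label{stress}
\int_\Omega\Bigl(\frac12|\nabla\theta_a|^2\dv X-\nabla\theta_a\cdot DX\nabla\theta_a\Bigr)dx=\sum_jX_j\cdot\nabla_{a_j}W(a).
\end{equation}
In what follows $\e$ is small. Constants $c,C>0$ and terms $o(1)$ are uniform for $a$ in compact subsets of $\Omega_*^N$.

\subsection{A notion of distance from a vortex configuration}
\begin{definition}
For $u\colon\Sigma\to S^1$ and $a\in\Omega^N_*$ we set
$$
\de(u,a)=\inf_{h\in H^1(\Omega)}\Bigl(\|\nabla h\|+\frac1\e\|u-u_ae^{ih}\|\Bigr).
$$
\end{definition}
This distance is related to the seminorm $[f]^2=\e^{-2}\iint\rho_\e(x-y)|f(p)-f(q)|^2dp\,dq$. By chaining, we obtain an equivalent seminorm if we replace $\rho$ by the indicator function of any fixed ball centred at $0$. For a real function $f\in L^2(\Sigma)$ let
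$$
f^\e(x)=\frac{\int\rho_\e(x-y)f(q)\,dq}{\int\rho_\e(x-y)\,dq},\qquad
e_f(x)^2=\frac1{\e^2}\int_{\{|y-x|<3\e\}}|f(q)-f^\e(x)|^2dq .
$$
The Jensen and Fubini theorems give
\begin{equation}\label{moll}
\e|\nabla f^\e|\le Ce_f\le C[f],\qquad \|e_f\|+\|f-f^\e\|\le C\e[f].
\end{equation}
Conversely, $[h+z]\le C(\|\nabla h\|+\|z\|/\e)$. Hence $[\,\cdot\,]$ satisfies a Poincar\'e inequality uniformly in $\e$, and
\begin{equation}\label{lift}
c\,\de(u,a)\le\inf\{[f]:u=u_ae^{if}\}\le C\de(u,a).
\end{equation}
We also have
\begin{equation}\label{shift}
\de(u,a')\le\de(u,a)+C(|a-a'|/\e)^{1/2}\qquad\hbox{if }|a-a'|\le\e .
\end{equation}
Indeed, let $h$ be $\theta_a-\theta_{a'}$ multiplied by a cut-off function which is $0$ for $r_a\le2\e$ and $1$ for $r_a\ge3\e$. With a suitable choice of the constant phases, $|\nabla h|\le C|a-a'|/(r_a+\e)^2$. Moreover $|u_a-u_{a'}e^{ih}|$ vanishes for $r_a\ge3\e$ and is bounded by $C\min\{1,|a-a'|/r_a\}$.

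\subsection{The main result}
We locate the vortices of a solution at the zeros of its field $w$.

\begin{theorem}[Motion law]\label{main}
Let $\bar a\colon[0,T]\to\Omega^N_*$ solve \eqref{law} with $\bar a(0)=a^0$. There exists $\delta_*>0$ with the following property. Let $\sigma=\sigma_\e>0$ satisfy
\begin{equation}\label{sigma}
\sigma|\log\e|^{1/2}\to0,\qquad |\log\sigma|\,|\log\e|^{-3/2}\to0,
\end{equation}
and let $u_\e$ solve \eqref{flow} with $\de(u^0_\e,a^0)\le\delta_*$. Then, for small $\e$ and all $t\in[0,T]$, the field of $u_\e(t)$ has exactly $N$ zeros $a_\e(t)=(a_{\e,1}(t),\dots,a_{\e,N}(t))$, of degrees $d_1,\dots,d_N$, and
\begin{enumerate}
\item[\rm(i)] $a_\e\to\bar a$ uniformly on $[0,T]$;
\item[\rm(ii)] for each $t_0>0$, uniformly on $[t_0,T]$, we have $\de(u_\e(t),a_\e(t))\to0$ and
$$E_\e(u_\e(t))=N(\pi|\log\e|+\gamma)+W(\bar a(t))+o(1),$$
where $\gamma$ is the constant in \eqref{gamma} below.
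\end{enumerate}
\end{theorem}

The second result concerns the exact gradient flow of \eqref{F}. We call the initial data \emph{well prepared} if $\de(u_\e^0,a^0)\to0$. An example is $u^0_\e=u_{a^0}$.

\begin{theorem}[Identical oscillators]\label{zero}
Let $\sigma=0$ and $a^0\in\Omega^N_*$.
\begin{enumerate}
\item[\rm(i)] {\rm(speed limit)} For well-prepared data, every sequence $\e\to0$ has a subsequence along which the zeros $a_\e$ converge uniformly, on some nontrivial interval $[0,T']$, to a curve $a$ with $a(0)=a^0$ and
$$\limsup_{t\to0^+}\frac{|a(t)-a^0|}t\le\frac2{3\pi}|\nabla W(a^0)| .$$
In particular, $a$ does not solve \eqref{GL} if $\nabla W(a^0)\neq0$.
\item[\rm(ii)] {\rm(pinning)} There exist well-prepared data such that $\sup_{0\le t\le1/\e}\de(u_\e(t),a^0)\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
The data in (ii) stay at rest if $\sigma=0$, but move according to \eqref{law} if $\sigma=\e^k$, however large $k$ is. Thus the condition $\sigma>0$ cannot be dropped from Theorem \ref{main}. We do not prove that \eqref{law} holds for $\sigma=0$ and the particular datum $u_{a^0}$, although we expect it. We also leave open the case $d\ge3$, where the computation in the Introduction suggests a normal velocity equal to two thirds of the mean curvature.
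\end{remark}

\section{The stability result}\label{stab}
Let $u_0(x)=x/|x|$. For $r,s>0$ and $k\in\mathbb Z$ set
$$\rho_k(r,s)=\int_{-\pi}^\pi\rho(r-se^{i\beta})\cos k\beta\,d\beta .$$
The function $\beta\mapsto\rho(r-se^{i\beta})$ is a superposition of indicator functions of intervals $(-A,A)$ with $0\le A\le\pi$. Since $|\sin kA|\le k\sin A$ for $k\ge1$, strictly so if $k\ge2$ and $0<A<\pi$, we have
\begin{equation}\label{modes}
|\rho_k|\le\rho_1\ \hbox{ for }k\ge1,\qquad |\rho_k|<\rho_1\ \hbox{ on }U=\{|r-s|<1<r+s\}\hbox{ for }k\ge2 .
\end{equation}
The field of $u_0$ is $w_0=\rho*u_0=\lambda(|x|)u_0$, where $\lambda(r)=\int_0^\infty\rho_1(r,s)s\,ds>0$. It is of class $C^2$, with $\nabla w_0(0)=\frac12\bigl(\int\rho(\xi)|\xi|^{-1}d\xi\bigr)\mathrm{Id}$, and $\lambda(r)\to\int\rho$ as $r\to\infty$. The inner integral in
\begin{equation}\label{gamma}
\gamma=\lim_{r\to\infty}\Bigl(\int_{B_r}\frac14\int_{\R^2}\rho(x-y)|u_0(x)-u_0(y)|^2dy\,dx-\pi\log r\Bigr)
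\end{equation}
is $2|x|^{-2}+O(|x|^{-3})$, so this limit exists.

\begin{lemma}[canonical maps are almost critical]\label{canon}
We have $E_\e(u_a)=N(\pi L+\gamma)+W(a)+o(1)$, $\|G(u_a)\|\le C$, and $|E'_\e(u_a)f|\le C\e^{1/3}[f]$ for all $f$.
\end{lemma}
\begin{proof}
Fix a small $r$. The part of $E_\e(u_a)$ with $r_a(x)>r$ tends to $\frac12\int_{\{r_a>r\}}|\nabla\theta_a|^2$. For $x\in B_r(a_j)$, replacing $u_a$ by $u_0(\cdot-a_j)^{d_j}$ changes $|u_a(x)-u_a(y)|^2$ by $O(\e^2/|x-a_j|)$. So this ball contributes $\pi\log(r/\e)+\gamma+O(r)+o(1)$. Letting $r\to0$ gives the expansion.

Next, $G(u_a)(x)=\e^{-2}\int_\Omega\rho_\e(x-y)\sin(\theta_a(y)-\theta_a(x))\,dy$. Suppose first that $B_\e(x)\subset\Omega$. If $r_a\ge\sqrt\e$, we expand in $y-x$. Odd terms cancel and $\Delta\theta_a=0$, so $|G(u_a)|\le C\e^2r_a^{-4}$. If $r_a\le\sqrt\e$, write $\theta_a(y)-\theta_a(x)=\alpha+\beta$ with $\beta=\Theta_j(y)-\Theta_j(x)$, and use
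$$\sin(\alpha+\beta)=\sin\alpha+\beta+O\bigl((1-\cos\alpha)|\beta|+\beta^2\bigr).$$
The term $\sin\alpha$ integrates to $0$ because $w_0$ is parallel to $u_0$, and $\beta$ integrates to $O(\e^2)$. In both cases $|G(u_a)|\le C\e(r_a+\e)^{-2}$. Within distance $\e$ of $\partial\Omega$, the vector $\int_\Omega\rho_\e(x-y)(y-x)\,dy$ is $O(\e)$ and is normal to $\partial\Omega$ up to $O(\e^2)$. The Neumann condition then gives $|G(u_a)|\le C$.

Hence $\|G(u_a)\|\le C$ and $\|G(u_a)\|_{L^{3/2}}\le C\e^{1/3}$. Since $G(u_a)$ has mean zero, we conclude by writing $f=f^\e+(f-f^\e)$ and using \eqref{moll} and the embedding $H^1\subset L^3$.
\end{proof}

If the zeros of $w$ are exactly $a_1,\dots,a_N$, we say that $u$ is \emph{centred at} $a$. In that case we write
$$
w=Rn,\quad R=|w|,\qquad n=u_ae^{i\varphi},\qquad u=ne^{i\psi},\quad|\psi|\le\pi,\qquad\zeta=u-n .
$$

\begin{lemma}[structure of the field]\label{field}
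Let $\delta=\de(u,a)+\e$ be small enough. Then $w$ has exactly $N$ zeros $a'_j$. They are nondegenerate, have degrees $d_j$, and satisfy $|a'-a|\le C\delta\e$. If $u$ is centred at $a$, then $\varphi$ can be chosen so that
\begin{enumerate}
\item[\rm(a)] $c\min\{1,r_a/\e\}\le R\le C\min\{1,r_a/\e\}$, and the singular values of $\e\nabla w(a_j)$ lie in $[c,C]$;
\item[\rm(b)] $|\varphi(x)-\varphi(y)|\le C\delta$ for $|x-y|\le\e$, and $[\varphi]+\|\zeta\|/\e\le C\delta$;
\item[\rm(c)] $|\nabla\varphi|\le C(1+\delta/r_a)+k$ for a function $k$ with $\|k\|\le C\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $u=u_ae^{if}$ with $[f]\le C\delta$, and fix $x\in\Omega$. If $x$ is in a small fixed neighbourhood of $a_j$, let $w_*=w_0((\cdot-a_j)/\e)$, conjugated if $d_j=-1$. Otherwise let $w_*=\rho_\e*1_\Omega$. Freezing $f$ and the smooth part of $\theta_a$ at $x$, we find $c_x\in S^1$ such that
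\begin{equation}\label{C2}
\e^l|\nabla^l(w-c_xw_*)|\le C(e_f(x)+\e)\le C\delta\quad\hbox{on }B_{2\e}(x)\cap\Omega,\quad l=0,1,2 .
\end{equation}
The only zero of $w_0$ is the origin, and it is nondegenerate. This proves the first claim and (a).

Let $u$ be centred at $a$. Taking $x=a_j$ in \eqref{C2} we get $|w-c_xw_*|\le C\delta r_a/\e$ on $B_{2\e}(a_j)$. Therefore we may choose $\varphi=f^\e+z$ with $|z|\le C\delta$ everywhere, and $|\nabla\varphi|\le C(1+\delta/r_a)$ for $r_a\le\e$. For $r_a\ge\e$, \eqref{C2} gives $|\nabla\varphi|\le C(1+e_f/\e)$. In the same region $w=e^{if^\e}w_a+O(e_f)$, where $w_a$ is the field of $u_a$, so that $|z|\le C(e_f+\e^2|G(u_a)|)$. Thus $\|z\|\le C\delta\e$, and (b) and (c) follow from \eqref{moll}.
\end{proof}

The next lemma is the nondegeneracy of $x/|x|$. As in the Ginzburg-Landau case \cite{Mironescu}, it is proved by separating angular modes and using the Jacobi fields given by the symmetries. Write $\kappa(x,y)=\rho(x-y)\,u_0(x)\cdot u_0(y)$.

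\begin{lemma}[nondegeneracy]\label{nondeg}
{\rm(i)} If $\varphi\in L^\infty_{\rm loc}(\R^2)$ and $\iint\rho(x-y)|\varphi(x)-\varphi(y)|^2<\infty$, then
$$H_0(\varphi)=\frac12\iint\kappa(x,y)|\varphi(x)-\varphi(y)|^2dx\,dy\ge0,$$
with equality only if $\varphi$ is constant.

{\rm(ii)} If $\psi\in L^2(\R^2\times[-1,1];\lambda\,dp)$, then
$$B_0(\psi)=\int\lambda\psi^2dp+\iint\kappa(x,y)\psi(p)\psi(q)\,dp\,dq\ge0,$$
with equality only if $\psi=0$.
\end{lemma}
\begin{proof}
For $f=\sum_kf_k(r)e^{ik\alpha}\in L^2(\lambda\,dx)$ let $Q_\pm(f)=\int\lambda f^2\pm\iint\kappa f(x)f(y)$. On the $k$-th mode, $\kappa$ acts through the kernel $T_k=\frac12(\rho_{k-1}+\rho_{k+1})$. We have $T_0=\rho_1$. We also have $T_1=\int\rho(r-se^{i\beta})\cos^2\beta\,d\beta\ge0$, with $T_1>0$ on $U$. By \eqref{modes}, $|T_k|\le\rho_1$ for $|k|\ge2$, strictly on $U$.

Set $(K_k,h_k)=(T_1,1/r)$ if $|k|=1$, and $(K_k,h_k)=(\rho_1,1)$ otherwise. Then
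$$\int_0^\infty K_k(r,s)h_k(s)s\,ds=\lambda(r)h_k(r).$$
For $|k|=1$ this is the component along $iu_0$ of the identity $\rho*\partial_1u_0=\partial_1(\lambda u_0)$. With $F_k=f_k/h_k$ we obtain
$$
Q_\pm(f)=\pi\sum_k\iint\Bigl(K_k\bigl(|F_k(r)|^2+|F_k(s)|^2\bigr)\pm2T_k\,F_k(r)\cdot F_k(s)\Bigr)h_k(r)h_k(s)\,rs\,dr\,ds,
$$
and all integrands are nonnegative. Suppose that they all vanish. Then $F_k=0$ for $|k|\ge2$, and $F_k(r)=\mp F_k(s)$ a.e.\ on $U$ for $|k|\le1$. The set $U$ contains a neighbourhood of the diagonal for $r>1/2$, and links each smaller $r$ to an interval of values $s>1/2$. Hence, for $|k|\le1$, $F_k$ is zero in the case of $Q_+$ and constant in the case of $Q_-$.

Claim (ii) follows, since $B_0(\psi)=Q_+(\bar\psi)+\int\lambda(\psi-\bar\psi)^2dp$, where $\bar\psi$ is the mean in $\omega$. For (i), note that $H_0=Q_-$ on bounded functions with compact support. By truncation and logarithmic cut-off, such functions approximate $\varphi$ both in $L^2_{\rm loc}$ and in the seminorm. By Fatou's Lemma, $H_0(\varphi)$ is at least the sum above. If it vanishes, then $\varphi$ is a constant plus a linear combination of $\cos\alpha/r$ and $\sin\alpha/r$. The latter is zero because $\varphi$ is locally bounded.
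\end{proof}

\begin{proposition}[stability and rigidity]\label{coer}
For each compact $\mathcal K\subset\Omega^N_*$ there exists $\delta_0>0$ such that the following holds for small $\e$. Let $u$ be centred at $a\in\mathcal K$ with $\de(u,a)\le\delta_0$, and let $S^2=[\varphi]^2+\e^{-2}\int R|\zeta|^2dp$.
\begin{enumerate}
\item[\rm(i)] We have $E_\e(u)-E_\e(u_a)+\e^{1/2}\ge cS^2$ and $\de(u,a)^3\le CS^2$.
\item[\rm(ii)] If along a sequence $\e\to0$ we have $\|G(u)\|\to0$ and $\|\zeta\|/\e\to0$, then $\de(u,a)\to0$ and $E_\e(u)-E_\e(u_a)\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: expansion.} By Lemma \ref{field} we have $S\le C\delta$. Splitting at $R=S^{2/3}$ and using (a), we get $\|\zeta\|^2/\e^2\le CS^{4/3}$. By \eqref{lift}, this gives $\de(u,a)\le CS^{2/3}$. Set
\begin{align*}
H(\varphi)&=\frac1{2\e^2}\iint\rho_\e(x-y)\,u_a(x)\cdot u_a(y)\,|\varphi(x)-\varphi(y)|^2dx\,dy,\\
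B(\zeta)&=\frac1{\e^2}\int R|\zeta|^2dp+\frac1{\e^2}\iint\rho_\e(x-y)\,\zeta(p)\cdot\zeta(q)\,dp\,dq .
\end{align*}
Since $1/R$ has bounded averages on balls of radius $\e$, we have $|H(\varphi)|+|B(\zeta)|\le CS^2$. Expanding the quadratic energy gives $2(E_\e(u)-E_\e(n))=B(\zeta)$ exactly. We expand $E_\e(n)$ by Taylor's formula, using (b) and Lemma \ref{canon}, and obtain
\begin{equation}\label{exp}
2\bigl(E_\e(u)-E_\e(u_a)\bigr)=H(\varphi)+B(\zeta)+O(\delta S^2+\e^{1/3}S).
\end{equation}
Suppose that (i) fails. Then there is a sequence with $\delta\to0$ and $E_\e(u)-E_\e(u_a)+\e^{1/2}\le o(S^2)$. By \eqref{exp}, $S\ge c\e^{1/4}$, and therefore
\begin{equation}\label{contra}
\limsup\,(H(\varphi)+B(\zeta))/S^2\le0 .
\end{equation}

\emph{Step 2: blow-up.} Rescale by $x\mapsto a_j+\e x$, conjugating if $d_j=-1$, and let $\chi$ be the mean of $\varphi$ on $B_1$. Fix $K$. By the Poincar\'e inequality and the integrability of $1/R$, we have $\|u-c_ju_0\|_{L^1(\{|x|<K+1\})}\le C_KS$, where $c_j=e^{i\chi}e^{i\Theta_j(a_j)}$. Hence $\|w-c_jw_0\|_{C^1(B_K)}\le C_KS$. Since $w(0)=0$, it follows that $|\varphi-\chi|\le C_KS$ and $|\nabla\varphi|\le C_KS/|x|$ on $B_K$. Up to a subsequence, $(\varphi-\chi)/S$ converges in $L^2_{\rm loc}$ to a function $\varphi_j$ as in Lemma \ref{nondeg}(i).

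Moreover $R/\lambda\to1$ locally uniformly, and $\bar c_j\zeta/S$ converges locally weakly in $L^2(\lambda\,dp)$. Since $\zeta\cdot n=-|\zeta|^2/2$, the limit is orthogonal to $u_0$. So it equals $iu_0\psi_j$, with $\psi_j$ as in Lemma \ref{nondeg}(ii). As $1/\lambda$ is locally integrable and $\rho$ is continuous, the convolution term of $B/S^2$ passes to the limit on bounded sets.

\emph{Step 3: the outer region.} Take $K$ large. Call a pair $(x,y)$ inner if both points lie in the same ball $B_{K\e}(a_j)$. For all other pairs with $|x-y|<\e$ we have $u_a(x)\cdot u_a(y)\ge\frac12$. So these pairs contribute to $H(\varphi)$ at least a quarter of their contribution to $[\varphi]^2$.

Write $\zeta=\zeta^{\rm in}+\zeta^{\rm out}$, where $\zeta^{\rm out}=\zeta1_{\{r_a>K\e\}}$. Then
$$
\e^2B(\zeta^{\rm out})=\frac12\iint\rho_\e(x-y)|\zeta^{\rm out}(p)+\zeta^{\rm out}(q)|^2dp\,dq-\int(\rho_\e*1_\Omega-R)|\zeta^{\rm out}|^2dp .
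$$
The first term is at least $c\|\zeta^{\rm out}\|^2$. To see this, average the identity $2z=(z+z')-(z'+z'')+(z''+z)$ over the values at triples of points within distance $\e/4$. By \eqref{C2}, $\rho_\e*1_\Omega-R$ is uniformly small on $\{r_a>K\e\}$ if $K$ is large and $\delta$ is small. Hence $B(\zeta^{\rm out})\ge c\e^{-2}\int R|\zeta^{\rm out}|^2dp$. Finally, the limit of the cross term between $\zeta^{\rm in}$ and $\zeta^{\rm out}$ in $B(\zeta)/S^2$ is bounded by $C\sum_j\int_{\{K-1<|x|<K+1\}}\psi_j^2\,dp$, which tends to $0$ as $K\to\infty$.

Drop the nonnegative outer terms in \eqref{contra}, pass to the limit, and let $K\to\infty$. We obtain $\sum_j(H_0(\varphi_j)+B_0(\psi_j))\le0$. By Lemma \ref{nondeg}, $\varphi_j$ is constant and $\psi_j=0$. Now fix a large $K$. The inner parts of $H(\varphi)$ and $[\varphi]^2$, and all convolution terms containing $\zeta^{\rm in}$, are $o(S^2)$. The remaining terms give $H(\varphi)+B(\zeta)\ge(c-o(1))S^2$. This contradicts \eqref{contra} and proves (i).

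\emph{Step 4: rigidity.} Under the assumptions of (ii), $B(\zeta)\to0$. Also $|E'_\e(u)\varphi|\le C\|G(u)\|[\varphi]\to0$ and $|E'_\e(u)\varphi-E'_\e(n)\varphi|\le C[\varphi]\|\zeta\|/\e\to0$. By Taylor's formula,
$$E_\e'(n)\varphi=E'_\e(u_a)\varphi+H(\varphi)+O(\delta[\varphi]^2).$$
Hence $H(\varphi)\le C\delta_0S^2+o(1)$. Now \eqref{exp} and (i) give $cS^2\le C\delta_0S^2+o(1)$, with $c$ and $C$ unaffected by reducing $\delta_0$. So $S\to0$ if $\delta_0$ is small enough, and the claim follows.
\end{proof}

The force exerted by the spins which are not aligned with the field is measured by
$$M(u)=\e^{-3}\|u-n\|^2 .$$

\begin{lemma}[lower bound for the slope]\label{slope}
Let $u_\e$ be centred at $a_\e\to a\in\Omega^N_*$, with $\de(u_\e,a_\e)\to0$ and $M(u_\e)\to0$. Then
$$\liminf_{\e\to0}L\|G(u_\e)\|^2\ge\frac2{3\pi}|\nabla W(a)|^2 .$$
\end{lemma}
\begin{proof}
Let $X$ be as in \eqref{stress}, and set
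\begin{gather*}
k_X(x,y)=\dv_x\bigl(\rho_\e(x-y)X(x)\bigr)+\dv_y\bigl(\rho_\e(x-y)X(y)\bigr),\\
\mathcal F(u)=\frac1{4\e^2}\iint k_X(x,y)|u(p)-u(q)|^2dp\,dq .
\end{gather*}
We have $|k_X|\le C\e^{-2}1_{\{|x-y|<\e\}}$, and $k_X=0$ near the vortices. So \eqref{lift} gives $\mathcal F(u_\e)-\mathcal F(u_{a_\e})\to0$. By Taylor's formula, $\mathcal F(u_{a_\e})$ tends to the left-hand side of \eqref{stress}.

On the other hand, by symmetry $\mathcal F(u)=-\e^{-2}\int u\cdot\dv(Xw)\,dp$. Write locally $n=e^{i\vartheta}$, and note that $G(u)=-\e^{-2}R\sin\psi$ and $\int\dv(RX)=0$. We obtain
$$
\mathcal F(u)=\frac1{\e^2}\int(1-\cos\psi)\dv(RX)\,dp+\int G(u)\,X\cdot\nabla\vartheta\,dp .
$$
Since $|\nabla w|\le C/\e$, the first term is $O(M)$. For the same reason, the part of the second term with $r_{a_\e}<\e^{3/2}$ is $O(M^{1/2})$. By Lemma \ref{field}(c), $\int_{\{r_{a_\e}>\e^{3/2}\}}|\nabla\varphi|^2=o(L)$, so that
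$$
\int_{\{r_{a_\e}>\e^{3/2}\}}|X\cdot\nabla\vartheta|^2dx=\Bigl(\frac{3\pi}2\sum_j|X_j|^2+o(1)\Bigr)L .
$$
We conclude by the Cauchy-Schwarz inequality, choosing $X_j=\nabla_{a_j}W(a)$.
\end{proof}

\section{The alignment result}\label{align}
Fix $T>0$, a compact neighbourhood $\mathcal K$ of $a^0$, and the corresponding $\delta_0$. Let $u=u_\e$ solve \eqref{flow}, with $\sigma\ge0$, $\sigma\sqrt L\to0$ and $\de(u^0_\e,a^0)\le\delta_*$. We choose $\delta_*$ small in terms of $\delta_0$. By Lemma \ref{field} and \eqref{shift}, $u^0_\e$ is then centred at a point $a_\e(0)=a^0+O(\e)$, with $\de(u_\e^0,a_\e(0))<\delta_0$.

Let $T_\e\le T$ be the largest time up to which $u(t)$ is centred at a continuously varying point $a_\e(t)\in\mathcal K$, with $\de(u(t),a_\e(t))\le\delta_0$. The zeros are nondegenerate, so $a_\e$ is of class $C^1$. If $T_\e<T$, then
\begin{equation}\label{exit}
a_\e(T_\e)\in\partial\mathcal K\quad\hbox{or}\quad\de(u(T_\e),a_\e(T_\e))=\delta_0 .
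\end{equation}
From now on all times lie in $[0,T_\e]$. Define the dissipation and the excess by
$$D(t)=L\|G(u(t))\|^2,\qquad\mathcal E(t)=E_\e(u(t))-E_\e(u_{a_\e(t)}).$$
We have $|E_\e(u_ae^{if})-E_\e(u_a)-E'_\e(u_a)f|\le\frac14[f]^2$, so Lemma \ref{canon} gives
\begin{equation}\label{init}
\mathcal E(0)\le C\de(u^0_\e,a^0)^2+o(1).
\end{equation}
Moreover $\frac d{dt}E_\e(u)=-D+O(\sigma\sqrt{LD})$, and $\mathcal E\ge-\e^{1/2}$ by Proposition \ref{coer}. Hence $\int_0^{T_\e}D\,dt\le C$ and, uniformly in $t_1\le t_2$,
\begin{equation}\label{balance}
\mathcal E(t_2)+\int_{t_1}^{t_2}D\,dt=\mathcal E(t_1)+W(a_\e(t_1))-W(a_\e(t_2))+o(1).
\end{equation}

We now pass to \emph{core variables}. We measure lengths in units of $\e^{3/2}$, keeping the names of points and sets, and put $t=\e^{3/2}s/L$. Let
$$b=\e^{-1/2}w,\qquad Z=\e^{-1/2},\qquad\sigma'=\e^{3/2}\sigma,\qquad v=(D/L)^{1/2}+C\sigma .$$
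Here $Z$ is the interaction range in the new units. The equation becomes
\begin{equation}\label{core}
\partial_s\theta=\sigma'\omega+\operatorname{Im}(b\bar u)=\sigma'\omega-|b|\sin\psi .
\end{equation}
With norms and measures taken in core variables, we have $M=\|u-n\|^2$ and
\begin{equation}\label{v}
\|\partial_s\theta\|\le v,\qquad\bigl\||b|\sin\psi\bigr\|\le v,\qquad\int v^2ds\le C\e^{-3/2}.
\end{equation}
By Lemma \ref{field}, $|b|$ is comparable to $\min\{r_{a_\e},Z\}$, and $\nabla b$ is uniformly invertible at the zeros. Differentiating the convolution and using the Cauchy-Schwarz inequality, we get
\begin{equation}\label{b}
|\nabla b|\le C,\qquad|\nabla^2b|\le C/Z,\qquad|\partial_sb|\le Cv,\qquad|\nabla\partial_sb|\le Cv/Z .
\end{equation}
In particular $|\partial_sa_\e|\le Cv$. Moreover,
\begin{equation}\label{sub}
|\{|b|\le r\}|\le Cr^2\quad\hbox{for }r\le cZ,\qquad\|\sin\psi\|^2\le Cv\quad\hbox{if }v\le1 .
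\end{equation}
The second bound follows from the first and \eqref{v}, by splitting at $|b|=\sqrt v$.

The bound $|\partial_sa_\e|\le Cv$ is not strong enough. We gain a factor $\sqrt L$ from the fact that a displacement of a zero turns the spins at many scales.

\begin{lemma}[displacement of the zeros]\label{disp}
In core variables,
\begin{equation}\label{d1}
|a_\e(s_2)-a_\e(s_1)|\le\frac C{\sqrt L}\int_{s_1}^{s_2}v\,ds+C\e^{1/16}\Bigl(1+\int_{s_1}^{s_2}v^2ds\Bigr).
\end{equation}
Consequently, in the original variables,
\begin{equation}\label{d2}
|a_\e(t_2)-a_\e(t_1)|\le C\int_{t_1}^{t_2}\bigl(1+\sqrt D+\e^{1/16}D\bigr)dt+C\e^{25/16}.
\end{equation}
\end{lemma}
\begin{proof}
Note that $\e^{1/16}=Z^{-1/8}$. Assume first that $\int_{s_1}^{s_2}v\le1$ and $v(s_1),v(s_2)\le Z^{1/8}$. Place $a_{\e,j}(s_1)$ at the origin, and set $A=\nabla b(0,s_1)$ and $\ell=a_{\e,j}(s_2)$, so that $|\ell|\le C$. On the annulus $\mathcal A=\{Z^{1/4}<|x|<Z^{1/3}\}$, \eqref{b} gives
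$$b(x,s_1)=Ax+O(|x|^2/Z),\qquad b(x,s_2)=A(x-\ell)+O(|x|^2/Z).$$
So the angle $\alpha(x)$ between these two vectors satisfies $|\sin\alpha|\ge c|x\wedge\ell|/|x|^2-C|x|/Z$. It follows that $\|\sin\alpha\|_{L^2(\mathcal A)}\ge c\sqrt L|\ell|-CZ^{-1/3}$. On the other hand,
$$|\sin\alpha|\le|\theta(s_2)-\theta(s_1)|+|\sin\psi(s_1)|+|\sin\psi(s_2)| .$$
Since $|b|\ge cZ^{1/4}$ on $\mathcal A$, \eqref{v} gives $\|\sin\alpha\|_{L^2(\mathcal A)}\le\int_{s_1}^{s_2}v+CZ^{-1/8}$. This proves \eqref{d1} in this case.

If only $\int_{s_1}^{s_2}v\le1$ is assumed, we apply the estimate between the first and the last time at which $v\le Z^{1/8}$. On the rest of the interval we use $|\partial_sa_\e|\le Cv\le CZ^{-1/8}v^2$. A general interval splits into at most $1+\int_{s_1}^{s_2}v$ intervals of this type, and $Z^{-1/8}\le L^{-1/2}$.
\end{proof}

The next lemma is the only place where we use that the frequencies are spread.

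\begin{lemma}[lifetime of reversed spins]\label{life}
Let $\sigma>0$, $\Lambda=16L+2|\log\sigma|$, and $s_2-s_1\ge\Lambda$. The set of those $p$ for which $|\psi(p,s)|\ge2\pi/3$ for all $s\in[s_1,s_2]$ has measure at most $C\Lambda^2(s_2-s_1)^{-2}+C\e^{1/2}$, in core variables.
\end{lemma}
\begin{proof}
The field $b$ and the initial datum do not depend on $\omega$. By \eqref{core}, $Y=\partial_\omega\theta$ solves $\partial_sY=\sigma'-(b\cdot u)Y$ with $Y(0)=0$. Hence
$$Y(s_2)=\sigma'\int_0^{s_2}\exp\Bigl(-\int_s^{s_2}b\cdot u\Bigr)ds\ge0 .$$
Since $|\partial_s\theta|\le CZ$ and $s_2\le TL\e^{-3/2}$, we have
$$\int_{-1}^1Y(s_2)\,d\omega=\theta(x,1,s_2)-\theta(x,-1,s_2)\le\e^{-3}.$$
The rescaled domain has area $C\e^{-3}$ and $g$ is bounded, so $\int Y(s_2)\,dp\le C\e^{-6}$.

For $p$ as in the statement, $b\cdot u\le-|b|/2$ on $[s_1,s_2]$. If $\int_{s_1+1}^{s_2}|b|\,ds\ge\Lambda$, then $Y(s_2)\ge\sigma'e^{\Lambda/2}=\e^{-13/2}$. These oscillators have measure at most $C\e^{1/2}$. For each of the others, $|b|\le2\Lambda/(s_2-s_1-1)$ during at least half of the interval $[s_1+1,s_2]$. Fubini's Theorem and \eqref{sub} bound their measure by $C\Lambda^2(s_2-s_1)^{-2}$.
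\end{proof}

\begin{proposition}[alignment]\label{al}
If \eqref{sigma} holds, then $|\{t\in[0,T_\e]:M(u(t))>\eta\}|\to0$ for every $\eta>0$.
\end{proposition}
\begin{proof}
We work in core variables. Let $\tau=\sqrt L$. By \eqref{sigma} we may choose integers $k_0$ such that $\tau_1=k_0\tau$ satisfies
$$\Lambda/\tau_1\to0,\qquad\tau_1/L^{3/2}\to0 .$$
Fix $K>1$, and consider a time $s\ge\tau_1$ such that
\begin{equation}\label{good}
v(s)\le L^{-1/4},\qquad\int_{s-\tau_1}^sv^2\le K\tau_1/L .
\end{equation}
By \eqref{v} and Chebyshev's inequality, the other times correspond to a set of measure at most $C/K+o(1)$ in the variable $t$. So it suffices to show that $M\to0$ uniformly at the times \eqref{good}.

\emph{Step 1: few spins see a fast change of the field.} Divide $[s-\tau_1,s]$ into consecutive intervals $J_1,\dots,J_{k_0}$ of length $\tau$. Let $\ell_k$ be the oscillation of $a_\e$ on $J_k$, and let $b_k(x)$ be the field at the left endpoint of $J_k$. By \eqref{d1} and \eqref{good},
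$$
\sum_k\ell_k^2\le\frac{C\tau}L\int_{s-\tau_1}^sv^2+o(1)\le\frac{CK\tau_1}{L^{3/2}}+o(1)\to0 .
$$
Also $\int_{s-\tau_1}^sv\le\sqrt KL$. Hence, by \eqref{b}, during $J_k$ the function $b-b_k$ is bounded by $C\sqrt KL$ and its gradient by $C\sqrt KL/Z$. At the zeros of $b_k$ it is bounded by $C\ell_k$. Since $|b_k|$ is comparable to the distance from its zeros truncated at $Z$, we obtain
$$|b-b_k|\le C\ell_k+C\sqrt KLZ^{-1}|b_k|\qquad\hbox{during }J_k .$$
Let $P$ be the set of those $x$ such that $|b_k(x)|\le C_1(\ell_k+1/\tau)$ for some $k$, where $C_1$ is a large constant. By \eqref{sub},
$$|P|\le C\sum_k\ell_k^2+Ck_0/\tau^2\to0 .$$
For $x\notin P$ and every $k$ we have
$$|b-b_k|\le|b_k|/100\ \hbox{ during }J_k,\qquad\sigma'\le|b_k|/100,\qquad|b_k|\tau\ge10 .$$

\emph{Step 2: the other spins are aligned or stay reversed.} Let $x\notin P$, and let $\beta\in[-\pi,\pi]$ be the angle from $b_k$ to $u$ during $J_k$. It differs from $\psi$ by at most $1/50$, modulo $2\pi$. By \eqref{core}, $\bigl|\partial_s\beta+|b_k|\sin\beta\bigr|\le|b_k|/50$. So $|\beta|$ decreases at rate at least $|b_k|/3$ whenever it lies in $[\pi/8,7\pi/8]$. This has two consequences:
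\begin{itemize}
\item if $|\psi|\le2\pi/3$ at some time in $J_k$, then $|\psi|\le3\pi/4$ at the end of $J_k$;
\item if $|\psi|\le3\pi/4$ at the start of $J_k$, then $|\psi|\le\pi/4$ at its end.
\end{itemize}
Therefore, if $|\psi(p,s)|>\pi/4$, then $|\psi|>2\pi/3$ on the whole of $[s-\tau_1,s-\tau]$. By Lemma \ref{life}, these oscillators have measure at most $C(\Lambda/\tau_1)^2+C\e^{1/2}\to0$.

Finally, $|u-n|^2\le2\sin^2\psi$ where $|\psi|\le\pi/4$. By \eqref{sub}, this region contributes at most $Cv(s)\to0$ to $M$.
\end{proof}

\section{Proof of the motion law}\label{proofs}
We keep the assumptions made at the beginning of Section \ref{align}, and return to the original variables. By \eqref{d2}, up to a subsequence, $T_\e\to T_*$ and $a_\e(\min\{t,T_\e\})$ converges uniformly to a curve $a\in H^1(0,T)$ with $a(0)=a^0$.

We have $T_*>0$. Otherwise $a_\e(T_\e)\to a^0$, and \eqref{init} and \eqref{balance} give $\mathcal E(T_\e)\le C\delta_*^2+o(1)$. If $C\delta_*^2$ is small compared with $\delta_0^3$, Proposition \ref{coer}(i) then contradicts \eqref{exit}. This fixes $\delta_*$.

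The following bound does not need alignment, because it only uses $u^2$. It therefore holds also for $\sigma=0$.

\begin{lemma}[lower bound for the velocity]\label{vel}
For all $C_0,\eta>0$ there exists $\delta>0$ with the following property. Let $J=[t_1,t_2]\subset[0,T_*)$, and suppose that for small $\e$ we have $\int_JD\,dt\le C_0|J|$ and $\de(u(t),a_\e(t))\le\delta$ on $J$. Then
$$\liminf_{\e\to0}\int_JD\,dt\ge\frac{3\pi}2\,\frac{|a(t_2)-a(t_1)|^2}{|J|}-\eta|J| .$$
\end{lemma}
\begin{proof}
Fix $K>1$ and a small $\beta>0$. For $r\in[\e^{3/2},1/L]$ let $h=\beta r/K$. In this proof $C$ may depend on $C_0$, but not on $K,\beta,\delta$ or $J$, and the terms $o(1)$ are uniform in $r$. For $t\in[t_1,t_2-h]$ put
$$
V(t)=\frac{a_\e(t+h)-a_\e(t)}h,\qquad Q(t)=\max_{t\le t'\le t+h}\frac{|a_\e(t')-a_\e(t)|}h .
$$
By \eqref{d2}, $Q\le Q_1+Q_2$ with $\int Q_1^2\le C|J|$ and $\int Q_2=o(1)$. Let $J'$ be the set of those $t$ for which $Q(t)\le K$ and $D(t),D(t+h)\le\sqrt L$. Its complement has measure at most $C|J|/K^2+o(1)$, so the integral of $|V|$ over the complement is at most $C|J|/K+o(1)$. Moreover $\int V\,dt\to\Delta:=a(t_2)-a(t_1)$, and $|\Delta|\le C|J|$. By Jensen's inequality,
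\begin{equation}\label{jensen}
\int_{J'}|V|^2dt\ge\frac{|\Delta|^2}{|J|}-\frac{C|J|}K-o(1).
\end{equation}

Let $t\in J'$ and $\mathcal A=\{r<|x-a_{\e,j}(t)|<2r\}$. At the times $t$ and $t+h$, \eqref{sub} gives $\|u^2-n^2\|=o(\e^{3/2})=o(r)$. By Lemma \ref{field}(c) and the Poincar\'e inequality, at each of these times $n^2$ is within distance $(C\delta+o(1))r$ in $L^2(\mathcal A)$ from a unimodular multiple of $u_0(\cdot-a_{\e,j})^{2d_j}$. On $B_2\setminus B_1$, for $|y|\le\beta$,
$$u_0(x-y)^2\,\overline{u_0(x)}^2=1-2i\,y\cdot\nabla\arg x+O(|y|^2).$$
The function $y\cdot\nabla\arg x$ has mean zero on this annulus, and its squared $L^2$-norm is $\pi\log2\,|y|^2$. We apply this with $y=hV_j(t)/r$, and use that $z\mapsto z^2$ is $2$-Lipschitz on $S^1$. We get
$$
\frac1h\|u(t+h)-u(t)\|_{L^2(\{x\in\mathcal A\})}\ge\bigl(\sqrt{\pi\log2}-C\beta\bigr)|V_j(t)|-\frac{CK\delta}\beta-o(1).
$$
For $t'\in[t,t+h]$, $\mathcal A$ is contained in $\mathcal A_{j,r}(t')=\{(1-\beta)r<|x-a_{\e,j}(t')|<(2+\beta)r\}$. We square, apply Jensen's inequality in time, integrate over $J'$, and sum over $j$. By \eqref{jensen},
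$$
\sum_j\int_J\int_{\{x\in\mathcal A_{j,r}(t)\}}|\partial_tu|^2dp\,dt\ge\pi\log2\,\frac{|\Delta|^2}{|J|}-C|J|\Bigl(\beta+\frac1K+\frac{K^2\delta}\beta\Bigr)-o(1).
$$
Now integrate with respect to $dr/r$ on $[\e^{3/2},1/L]$, whose total mass is $(\frac32+o(1))L$. On the left-hand side, each point is counted with weight at most $\log\frac{2+\beta}{1-\beta}=\log2+O(\beta)$. Moreover $L^{-1}\int_J\|\partial_tu\|^2dt=\int_JD\,dt+o(1)$. The claim follows by choosing first $\beta$ and $K$, and then $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
Take for $\mathcal K$ a compact neighbourhood of $\bar a([0,T])$. By Proposition \ref{al} and the bound on $\int D\,dt$, we may pass to a further subsequence such that $M(u(t))\to0$ and $\|G(u(t))\|\to0$ for a.e.\ $t\in(0,T_*)$. At such times $\|\zeta\|/\e=(\e M)^{1/2}\to0$, so $\mathcal E(t)\to0$ by Proposition \ref{coer}(ii). By \eqref{balance} and the continuity of $a$, it follows that $\mathcal E\to0$ uniformly on $[t_0,T_\e]$ for every $t_0\in(0,T_*)$. By Proposition \ref{coer}(i), the same is true of $\de(u(t),a_\e(t))$.

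Hence, for $0<t_1<t_2<T_*$,
$$\lim_{\e\to0}\int_{t_1}^{t_2}D\,dt=W(a(t_1))-W(a(t_2))\le C|a(t_2)-a(t_1)| .$$
Together with \eqref{d2}, this shows that the limit is at most $C(t_2-t_1)$. So Lemma \ref{vel} applies with every $\eta>0$. Lemma \ref{slope} applies at almost every time, and we combine it with Fatou's Lemma. Dividing by $t_2-t_1$ and letting $t_2\to t_1$, we obtain almost everywhere
$$
-\nabla W(a)\cdot\dot a\ge\frac{3\pi}2|\dot a|^2,\qquad-\nabla W(a)\cdot\dot a\ge\frac2{3\pi}|\nabla W(a)|^2 .
$$
The sum of these two inequalities says that $|\frac{3\pi}2\dot a+\nabla W(a)|^2\le0$. Thus $a=\bar a$ on $[0,T_*]$.

It follows that \eqref{exit} fails for small $\e$, so that $T_\e=T$. The limit does not depend on the subsequence, which proves (i). Claim (ii) follows from $\mathcal E\to0$ and Lemma \ref{canon}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{zero}} {\rm(i)} (speed limit)]
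Take $0<T'<T_*$ and $t\le T'$. By \eqref{init}, $\mathcal E(0)\le o(1)$. Hence \eqref{balance} gives
$$\mathcal E(t)+\int_0^tD\le W(a^0)-W(a(t))+o(1).$$
Combining this with \eqref{d2} and $\mathcal E\ge-o(1)$, we get $|a(t)-a^0|\le Ct$. Therefore $\int_0^tD\le Ct+o(1)$ and, by Proposition \ref{coer}(i), $\de(u,a_\e)^3\le Ct+o(1)$ on $[0,t]$. Given $\eta>0$, Lemma \ref{vel} thus applies on $[0,t]$ for all small $t$, and yields
$$\frac{3\pi}2\,\frac{|a(t)-a^0|^2}t-\eta t\le|\nabla W(a^0)|\,|a(t)-a^0|+Ct^2 .$$
We divide by $t$, and let $t\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{zero}} {\rm(ii)} (pinning)]
We construct a stationary state by constrained minimization, in the spirit of \cite{KS}. Both $E_\e(u)$ and $\de(u,a^0)$ depend on $u$ only through the mean $m=\int u\,g\,d\omega$, and every measurable $m$ with $|m|\le1$ is such a mean. For fixed $\e$, the energy is weakly$^*$ continuous in $m$. The distance is weakly$^*$ lower semicontinuous, and continuous in $L^1$.

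Fix $\delta_1>0$ so small that Proposition \ref{coer} applies, after centring, whenever $\de(\cdot,a^0)\le\delta_1$. Let $\mu>0$ be small and $O=\bigcup_jB_{\mu\e}(a^0_j)$. Let $m$ minimize $E_\e$ under the constraints
$$|m|\le1,\qquad m=0\hbox{ on }O,\qquad\de(m,a^0)\le\delta_1 .$$
The function $u_{a^0}1_{\Omega\setminus O}$ is admissible. The field of $u_{a^0}$ is at most $C(\mu+\e)$ on $O$, so this competitor gives $E_\e(m)\le E_\e(u_{a^0})+C\mu^3+o(1)$.

The minimizer is centred at some $a=a^0+O(\e)$, and Proposition \ref{coer}(i) gives $S^2\le C\mu^3$ for small $\e$. On $O$, the mean of $|\zeta|^2$ in $\omega$ equals $2$. So Lemma \ref{field}(a) gives
$$S^2\ge2\e^{-2}\int_OR\,dx\ge c\mu^2|a-a^0|/\e .$$
Hence $|a-a^0|\le C\mu\e$ and, by \eqref{shift}, $\de(m,a^0)\le C\mu^{1/2}<\delta_1$. The last constraint is therefore inactive. Varying $m$ towards $n1_{\Omega\setminus O}$ gives $\int_{\Omega\setminus O}w\cdot(n-m)\,dx\le0$, so that $m=n$ a.e.\ outside $O$.

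Now take $\chi_k\colon\Omega\to\{\pm1\}$ with $\chi_k=1$ outside $O$ and $\chi_k\rightharpoonup0$ in $O$, and put $u^0=\chi_kn$. Then $\de(u^0,a^0)\le C\mu^{1/2}$. As $k\to\infty$, the field of $u^0$ converges uniformly to $w=Rn$, so that $\|G(u^0)\|_{L^\infty}\to0$. By Gronwall's inequality, we can choose $k$ so large that the solution starting from $u^0$ stays within $\e^2$ of $u^0$ in $L^\infty$ up to time $1/\e$. We conclude by letting $\mu\to0$ slowly with $\e$.
\end{proof}

\end{document}
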